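# Tamm's theorem and complexification for all functions definable in $\mathbb R_{\mathrm{an},\exp}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaiser and Opris proved the parametric version of Tamm's theorem for log-analytic functions. We prove a structure theorem for arbitrary $\mathbb R_{\mathrm{an},\exp}$-definable families of germs. It shows that flat terms and unbounded variable exponents are the only obstructions to Tamm's theorem. We deduce Tamm's theorem for a class strictly larger than those treated before. We also deduce that the analytic locus of every definable function is definable, and that $\mathbb R_{\mathrm{an},\exp}$ has parametric global complexification.

## 1. Introduction

*Definable* means definable with parameters in $\mathbb R_{\mathrm{an},\exp}$, and *subanalytic* means globally subanalytic. We put $\mathbb N=\{0,1,\dots\}$ and $\log x=0$ for $x\le 0$.

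A *family* over a definable set $T$ is a definable function $f:T\times\mathbb R^m\to\mathbb R$, regarded as the collection of germs $f_t$ of $f(t,\cdot)$ at $0$. Partially defined functions are extended by zero. Put
$$T_k=\{t: f(t,\cdot)\text{ is }C^k\text{ near }0\},\qquad T_\omega=\{t: f(t,\cdot)\text{ is analytic near }0\}.$$
Each $T_k$ with $k\in\mathbb N$ is definable. The family has the *Tamm property* if $T_\omega=T_N$ for some $N\in\mathbb N$. The parametric Tamm theorem for a function $f(t,x)$ is the Tamm property of the family $f(t,x+y)$ with parameters $(t,x)$.

### 1.1 Previous results

Tamm [T] proved his theorem for subanalytic functions. The parametric version is known for the following classes.

- Functions definable in $\mathbb R_{\mathrm{an}}$ with real power functions (van den Dries–Miller [DM1]).
- Log-analytic functions, that is, piecewise compositions of subanalytic functions and $\log$ (Kaiser–Opris [KO, Theorem C]).
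- Compositions of log-analytic functions, exponentials of locally bounded functions, and fixed real powers (Opris [O1, O2]). This is the most general result I know of.

The theorem fails for general definable functions. The standard counterexamples are $e^{-1/|y|}$ and the family $|y|^t$, $t>0$. For the latter, $T_\omega$ is not even definable.

A related problem is *global complexification* [K2]: does every definable real analytic function have a definable holomorphic extension? Kaiser [K1] proved this for subanalytic families, and for a single definable function of one variable. Opris [O3] proved it for restricted log-exp-analytic functions, and records the case of $\mathbb R_{\mathrm{an},\exp}$ as unsolved.

### 1.2 New results

Call a family $g$ *convergent* if, as germs,
$$g(t,y)=a(t)+G\big(c(t),\,b(t)y\big).\tag{1}$$
Here $a,b:T\to\mathbb R$ and $c:T\to(-\varepsilon,\varepsilon)^l$ are definable. The real power series $G(X,Y)$ converges near the closed complex polydisc of radius $\varepsilon$ and satisfies $G(X,0)=0$.

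The *order* of a germ $h$ is
$$\operatorname{ord}h=\sup\{\lambda\in\mathbb R:\ |h(y)|\le|y|^\lambda\text{ for all small }y\ne0\}\in[-\infty,\infty].$$
In a family, the order is a definable function of the parameter. Taylor's formula gives:

**(O)** If $h$ is $C^k$, then $\operatorname{ord}h\in\mathbb N$ when its Taylor polynomial of degree $k$ is nonzero, and $\operatorname{ord}h\ge k$ otherwise. In particular, a nonzero analytic germ has order in $\mathbb N$.

**Theorem 1.** *Let $f$ be any family over $T$. There are $N\in\mathbb N$ and a finite partition of $T$ into definable analytic cells $Z$, each of one of the following types.*

- **(A)** *Analytic: $f$ is a convergent family over $Z$.*
- **(R)** *Rough: $Z\cap T_N=\emptyset$.*
- **(F)** *Flat: $f=g+h$ over $Z$, where $g$ is convergent and every $h_t$ is nonzero and of infinite order.*
- **(P)** *Variable power: $f=g+h$ over $Z$, where $g$ is convergent and $\rho(t)=\operatorname{ord}h_t$ is a real-valued analytic function on $Z$ that is unbounded above.*

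*Moreover, every cell $Z$ of type (F) or (P) in this partition satisfies:*

1. *$Z\cap T_\omega$ is nowhere dense in $Z$;*
2. *for every $k$ there is $t\in (Z\cap T_k)\setminus T_\omega$ with $\operatorname{ord}h_t\ge k$.*

*Hence $f$ has the Tamm property if and only if no cell of type (F) or (P) occurs.*

We next give an explicit class in which neither obstruction occurs. Let $U\subset\mathbb R^n\times\mathbb R^m$ be definable with open fibres $U_t$. Call a definable $u:U\to\mathbb R$ *tempered* if there is $\Lambda\in\mathbb N$ with the following property. For all $(t,x)\in U$ and $w\in\mathbb R^m$, either $u(t,x+sw)=0$ for all small $s>0$, or
$$s^{\Lambda}\le|u(t,x+sw)|\le s^{-\Lambda}\quad\text{for all small }s>0.$$
How small $s$ must be may depend on $(t,x,w)$.

Let $\mathcal T(U)$ be the smallest class of functions on $U$ that contains the coordinates and all definable functions of $t$, and is closed under:

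- composition with subanalytic functions and with $\log$;
- definition by cases over finite definable partitions;
- $\varphi\mapsto e^{\varphi}$, whenever $e^\varphi$ is tempered.

**Theorem 2.** *Every $f\in\mathcal T(U)$ is tempered. Moreover, there is $N$ such that for all $(t,x)\in U$, if $f(t,\cdot)$ is $C^N$ near $x$, then it is analytic near $x$.*

By the first assertion, $|u|^\alpha\in\mathcal T(U)$ whenever $u,\alpha\in\mathcal T(U)$ and $\alpha$ is bounded (with $0^\alpha:=0$). Exponentials of functions that are locally bounded in $x$ are tempered. So Theorem 2 contains the parametric Tamm theorems listed above. It also covers functions such as $|x|^{\arctan t}$ and $\exp(-\sqrt{|\log|x||})$, and the extension is strict (Remark 7.2). The two standard counterexamples show that the bound $\Lambda$ can neither be dropped nor be allowed to depend on $t$.

The remaining two theorems put no restriction on the exponentials.

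**Theorem 3.** *Let $\mathcal S$ be an expansion of the real field by $\exp$ and any collection of subanalytic sets, for example $\mathbb R_{\exp}$ or $\mathbb R_{\mathrm{an},\exp}$.*

- *(a) The set of points near which an $\mathcal S$-definable function on an open set is analytic is $\mathcal S$-definable.*
- *(b) The set of points of an $\mathcal S$-definable set near which it is an analytic submanifold is $\mathcal S$-definable.*
- *(c) For an $\mathcal S$-definable family, the interior of $T_\omega$ in $T$ is $\mathcal S$-definable. The set $T_\omega$ itself is $\mathcal S$-definable unless some definable function maps it onto an infinite subset of $\mathbb N$.*

**Theorem 4.** *Let $U$ be as above, and let $f:U\to\mathbb R$ be definable with every $f(t,\cdot)$ analytic. There are a definable $V\subset\mathbb R^n\times\mathbb C^m$ with open fibres, containing $U$, and a definable $F:V\to\mathbb C$ extending $f$, such that every $F(t,\cdot)$ is holomorphic.*

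Theorem 4 settles the complexification problem for $\mathbb R_{\mathrm{an},\exp}$, including its parametric form.

**Method.** The main step is Theorem 5.1: along every ultrafilter of definable parameter sets, Taylor series come from convergent families. For a single germ in one variable, convergence goes back to van den Dries, Macintyre and Marker [DMM2]. Our towers of logarithmically closed fields follow [DMM1, DMM2]. Lemma 4.1 is the valuation property of [DS1]. Its equivalence with preparation is known [DS2, N], and we include the short deduction.

## 2. Results used

We use standard o-minimality [D], including definable choice and dimension theory. We also use the exchange property of definable closure [PS].

Throughout, $\mathcal R$ denotes an expansion of the real field by subanalytic sets in which $\exp|_{[0,1]}$ is definable. It is polynomially bounded with field of exponents $\mathbb Q$. Only Section 8 needs $\mathcal R\ne\mathbb R_{\mathrm{an}}$.

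**Fact 1** ([DM2], [DMM1, Corollary 4.7]). The structure $\mathbb R_{\mathrm{an},\exp}$ is o-minimal and has analytic cell decomposition. Every definable function is piecewise given by terms built from real constants, ring operations, restricted analytic functions, $\exp$ and $\log$.

**Fact 2** ([DS1, DS2]). Every $(\mathcal R,\exp)$-definable function is piecewise a composition of $\mathcal R$-definable functions, $\exp$ and $\log$.

**Fact 3** (preparation). Let $F:\mathbb R^k\times\mathbb R\to\mathbb R$ be $\mathcal R$-definable.

(a) [DS2] The space $\mathbb R^{k+1}$ is a finite union of $\mathcal R$-definable pieces. On each piece, either $z=\theta(x)$, or $z\neq\theta(x)$ and
$$F(x,z)=a(x)\,|z-\theta(x)|^q\,W(x,z).$$
Here $a,\theta,W$ are $\mathcal R$-definable, $q\in\mathbb Q$, and $W$ lies between two positive constants.

(b) [LR] If $\mathcal R=\mathbb R_{\mathrm{an}}$, one can take
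$$W=\Phi\big(b_1(x)|z-\theta(x)|^{q_1},\dots,b_l(x)|z-\theta(x)|^{q_l}\big)$$
with $b_i$ subanalytic and $q_i\in\mathbb Q$. The argument of $\Phi$ ranges in a compact set near which $\Phi$ is analytic.

## 3. Convergent families along an ultrafilter

Fix an ultrafilter $\mathfrak p$ in the Boolean algebra of definable subsets of $T$. *Almost everywhere* (a.e.) means on some member of $\mathfrak p$. We will use *compactness* in the following form: if one member is chosen from every ultrafilter containing a definable set $D$, then finitely many of the chosen sets cover $D$.

Let $K$ be the ordered field of definable functions $T\to\mathbb R$ modulo equality a.e. By definable choice, it is an elementary extension of $\mathbb R_{\mathrm{an},\exp}$. An element of $K$ bounded in absolute value by a real number is the sum of a real number, its *standard part*, and an infinitesimal, possibly zero.

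Identify two families if their germs agree a.e. Let $\mathcal O_m$ be the set of families
$$g=a+G(c,by),\qquad y=(y_1,\dots,y_m),$$
where $a,b\in K$, $c$ is a tuple of infinitesimals of $K$, and $G\in\mathbb R\{X,Y\}$ is a convergent series with $G(X,0)=0$. Each such $g$ is a convergent family over some member of $\mathfrak p$.

If $G=\sum_{\alpha\neq0}G_\alpha(X)Y^\alpha$, the Taylor series of $g$ is
$$\hat g=a+\sum_{\alpha\ne0}G_\alpha(c)\,b^{|\alpha|}y^\alpha\in K[[y]].$$
Let $\hat{\mathcal O}_m$ be the set of these series.

**Lemma 3.1.**

- *(a) $\mathcal O_m$ is a $K$-algebra containing $y_1,\dots,y_m$.*
- *(b) If $g\in\mathcal O_k$, $u\in(\mathcal O_m)^k$ and $u(0)=0$, then $g(u)\in\mathcal O_m$.*
- *(c) If $u\in(\mathcal O_m)^k$, $u(0)$ has standard part $\beta\in\mathbb R^k$, and $\Phi$ is analytic near $\beta$, then $\Phi(u)\in\mathcal O_m$.*
- *(d) If $u\in\mathcal O_m$, then $e^u\in\mathcal O_m$. If also $u(0)>0$, then $\log u$ and all rational powers of $u$ lie in $\mathcal O_m$.*

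*Proof.* For every $\Psi\in\mathbb R\{X,Y\}$ we have $\Psi(c,by)\in\mathcal O_m$, by splitting off $\Psi(c,0)\in K$.

The element $b$ may be replaced by any $B>|b|$ in $K$. Indeed, $b/B=\beta+c'$ with $\beta$ real and $c'$ infinitesimal, and the series $G(X,(\beta+X')Y)$ converges. Thus finitely many elements of $\mathcal O_m$ can be written with common $b$ and $c$.

Given $\lambda\in K$, write $G=\sum_iY_iG^{(i)}$ and take $B>\max(|b|,|\lambda b|)$. Then
$$\lambda G(c,by)=\sum_i\frac{\lambda b}{B}\,(By_i)\,G^{(i)}\Big(c,\frac bB\,By\Big).$$
Splitting $\lambda b/B$ and $b/B$ into real and infinitesimal parts shows that this lies in $\mathcal O_m$. These remarks prove (a).

For (b), let $g=a+G(c,bz)$. By (a), after enlarging $c$, we have $bu=Q(c,b'y)$ with $Q(X,0)=0$. The series $G(X,Q(X,Y))$ converges, which proves (b).

For (c), write $u=\beta+c'+Q(c,by)$ and use the convergent series $\Phi(\beta+X'+Q(X,Y))$.

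For (d), apply (c) to $u-u(0)$ or to $u/u(0)$, and then use (a). ∎

**Lemma 3.2.** *Let $\iota(\alpha)=A\alpha+\beta$, where $\beta\in\mathbb N^m$ and $A$ is an $m\times m$ matrix over $\mathbb N$ with no zero column. If $\sum g_\alpha y^\alpha\in\hat{\mathcal O}_m$, then $\sum g_{\iota(\alpha)}y^\alpha\in\hat{\mathcal O}_m$.*

*Proof.* Write $g_\alpha=G_\alpha(c)b^{|\alpha|}$ for $\alpha\ne0$, and $|\iota(\alpha)|=n_0+\sum_i n_i\alpha_i$. Cauchy's estimates give $|G_\alpha|\le M\varepsilon^{-|\alpha|}$ on a fixed complex polydisc. Hence
$$G^*=\sum_{\alpha\ne0}G_{\iota(\alpha)}(X)Y^\alpha$$
converges. The required series is the Taylor series of
$$g_\beta+b^{n_0}G^*(c,b^{n_1}y_1,\dots,b^{n_m}y_m),$$
which lies in $\mathcal O_m$ by Lemma 3.1. ∎

**Lemma 3.3.** *Let finitely many definable functions $\varphi_i$ on $T\times\mathbb R^k$ be given. There is a partition of $T\times\mathbb R^k$ into finitely many cells, compatible with any given definable subset, such that every cell $E$ with open fibres has these properties:*

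- *each $\varphi_i(t,\cdot)$ is analytic on $E_t$;*
- *if $w_0\in K^k$ and $w_0(t)\in E_t$ a.e., then the family $w\mapsto\varphi_i(t,w_0(t)+w)$ lies in $\mathcal O_k$.*

*Proof.* By Fact 1, we can arrange that on each cell every $\varphi_i$ is given by a term. We can also arrange that $\sigma$, $\sigma-1$ and $\sigma+1$ have constant sign for every subterm $\sigma$.

On such a cell, each logarithm either has positive argument throughout or is identically zero. Each restricted analytic function either has its argument in the closed unit cube throughout or is identically zero. Both assertions now follow by induction on subterms, using Lemma 3.1. ∎

## 4. Germs in one variable

Let $\mathfrak p^+$ consist of the definable sets $E\subset T\times(0,\infty)$ such that, for a.e. $t$, we have $(t,s)\in E$ for all small $s>0$. By o-minimality, $\mathfrak p^+$ is an ultrafilter. Let $H$ be the field of definable functions of $(t,s)$ modulo $\mathfrak p^+$. It is an elementary extension of $K$.

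Let $v:H^\times\to\Gamma$ be the valuation whose ring is the convex hull of $K$. Thus $v(u)\ge0$ means that $\lim_{s\to0^+}u(t,s)$ is finite a.e., and $v(u)>0$ means that this limit is zero a.e. Since $H$ is real closed, $\Gamma$ is a $\mathbb Q$-vector space.

Call a field $K\subset L\subset H$ *closed* if it is closed under all $\mathcal R$-definable functions. Then $\Gamma(L)=v(L^\times)$ is a $\mathbb Q$-subspace of $\Gamma$. The smallest closed field containing $L$ and $u$ is
$$L\langle u\rangle=\{F(x,u): k\in\mathbb N,\ x\in L^k,\ F\text{ is }\mathcal R\text{-definable}\}.$$
This operation is definable closure in an o-minimal structure, so it has the exchange property.

**Lemma 4.1.** *Let $L$ be closed and $u\in H\setminus L$. If $\Gamma(L\langle u\rangle)\ne\Gamma(L)$, then $v(u-\theta)\notin\Gamma(L)$ for some $\theta\in L$. For any $\theta\in L$ with this property,*
$$\Gamma(L\langle u\rangle)=\Gamma(L)\oplus\mathbb Q\,v(u-\theta).$$

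*Proof.* Apply Fact 3(a) to a nonzero element $F(x,u)$ of $L\langle u\rangle$. The point $(x,u)$ lies in no piece of graph type, since $u\notin L$. Hence
$$v(F(x,u))=v(a)+q\,v(u-\theta)$$
with $a,\theta\in L$ and $q\in\mathbb Q$.

If $\theta,\theta'\in L$ and both $v(u-\theta)$ and $v(u-\theta')$ lie outside $\Gamma(L)$, then these values are equal. Otherwise the smaller would equal $v(\theta-\theta')\in\Gamma(L)$. Both assertions follow. ∎

In particular, $\Gamma(K\langle s\rangle)=\mathbb Q\,v(s)$.

Call a closed field *log-closed* if it contains the logarithms of its positive elements. Put $\ell_0=1/s$ and $\ell_{i+1}=\log\ell_i$, and let $L_0=K\langle\ell_0,\ell_1,\dots\rangle$.

**Lemma 4.2.**

- *(a) $L_0$ is log-closed, and the $v(\ell_i)$ form a basis of $\Gamma(L_0)$.*
- *(b) Let $L$ be log-closed, $\varphi\in L$ and $e^\varphi\notin L$. Then $v(e^\varphi)\notin\Gamma(L)$, and $L\langle e^\varphi\rangle$ is log-closed with value group $\Gamma(L)\oplus\mathbb Q\,v(e^\varphi)$.*
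- *(c) Let $\Delta\supset\Gamma(L_0)$ be a $\mathbb Q$-subspace of $\Gamma$. There is a log-closed $M\supset L_0$ with $\Gamma(M)\subset\Delta$ such that $e^\varphi\in M$ whenever $\varphi\in M$ and $v(e^\varphi)\in\Delta$.*

*Proof.* A positive $u\in H$ with $v(u)=0$ has the form $a(1+\delta)$ with $0<a\in K$ and $v(\delta)>0$. We have $\log a\in K$. Also, $\mathcal R$ defines $\exp$ near $0$ and $\log$ near $1$. So for every closed $L$ and every such $u$,
$$u\in L\iff\log u\in L.\tag{2}$$

It follows that a closed field $L$ is log-closed if $\Gamma(L)$ is spanned by the values of positive elements $u_i\in L$ with $\log u_i\in L$. Indeed, every positive element of $L$ is then a product of rational powers of the $u_i$ and an element of value $0$.

The $v(\ell_i)$ are linearly independent, by the growth rates of iterated logarithms. Lemma 4.1 and the criterion just proved give (a).

For (b), suppose that $v(e^\varphi)=v(u)$ with $0<u\in L$. Then $\log(e^\varphi/u)=\varphi-\log u\in L$. By (2), $e^\varphi\in L$, a contradiction. Lemma 4.1 and the criterion give the rest of (b).

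For (c), use Zorn's lemma to choose a maximal log-closed $M\supset L_0$ with $\Gamma(M)\subset\Delta$, and apply (b). ∎

**Proposition 4.3.** *Let $u\in H$ be represented by an $(\mathcal R,\exp)$-definable function. Then either $u\in K\langle s\rangle$, or $v(u-\theta)\in\Gamma\setminus\mathbb Q\,v(s)$ for some $\theta\in K\langle s\rangle$.*

*Proof.* By Fact 2, $u$ is obtained from $s$ and elements of $K$ by finitely many applications of $\mathcal R$-definable functions, $\log$ and $\exp$. Starting from $L_0$, adjoin the exponentials in the order in which they are computed, skipping those already present. By Lemma 4.2, every field obtained is log-closed, and every new generator has value outside the previous value group.

Only finitely many generators are needed to express $u$. Hence
$$u\in L=K\langle u_1,\dots,u_r\rangle,$$
where $u_1=s$ and $v(u_1),\dots,v(u_r)$ are linearly independent.

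Suppose that $u\notin K\langle s\rangle$. By exchange, $L$ is generated over $K\langle s,u\rangle$ by $r-2$ of the $u_i$. By Lemma 4.1, each generator raises the dimension of the value group by at most one. Therefore
$$r\le\dim\Gamma(L)\le\dim\Gamma(K\langle s,u\rangle)+r-2.$$
So $\Gamma(K\langle s,u\rangle)\ne\mathbb Q\,v(s)$, and Lemma 4.1 provides $\theta$. ∎

**Lemma 4.4.** *Let $\mathcal R=\mathbb R_{\mathrm{an}}$. Every element of $K\langle s\rangle$ has the form $s^{-j/d}g(s^{1/d})$, with $g\in\mathcal O_1$ and integers $j\ge0$, $d\ge1$.*

*Proof.* By Fact 3(b), the element equals
$$a|s-\xi|^q\,\Phi\big(b_1|s-\xi|^{q_1},\dots,b_l|s-\xi|^{q_l}\big),\qquad a,\xi,b_i\in K.$$
If $\xi\ne0$, then $|s-\xi|=|\xi|(1-s/\xi)$ and its rational powers lie in $\mathcal O_1$. In this case take $d=1$. If $\xi=0$, boundedness of the arguments forces $b_i=0$ or $q_i\ge0$ for each $i$. In this case let $d$ be a common denominator of $q$ and the $q_i$.

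In both cases the arguments of $\Phi$ are $g_i(s^{1/d})$ with $g_i\in\mathcal O_1$. The tuple $(g_i(0))_i$ lies a.e. in the compact set of Fact 3(b), and hence so does its standard part. Apply Lemma 3.1(c). ∎

## 5. Convergence of Taylor series

Let $f$ be a family with $T_k\in\mathfrak p$ for every $k$. Each Taylor coefficient $f_\alpha(t)$ is then defined a.e., so $f$ has a Taylor series $\hat f=\sum f_\alpha y^\alpha\in K[[y]]$. This makes sense even when $\bigcap_kT_k$ is empty.

**Theorem 5.1.** *If $T_k\in\mathfrak p$ for every $k$, then $\hat f\in\hat{\mathcal O}_m$.*

*Proof.* Take $\mathcal R=\mathbb R_{\mathrm{an}}$.

**The case $m=1$.** Let $u\in H$ be the class of $f(t,s)$. By Proposition 4.3, there is $\theta\in K\langle s\rangle$ with $u=\theta$ or $v(u-\theta)\notin\mathbb Q\,v(s)$. Write $\theta=s^{-j/d}g(s^{1/d})$ as in Lemma 4.4.

By Taylor's formula,
$$v\Big(u-\sum_{i\le k}f_is^i\Big)>k\,v(s)\qquad\text{for every }k.$$
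Thus $\hat f(s)$ is an asymptotic expansion of $u$. Likewise, $s^{-j/d}\hat g(s^{1/d})$ is an asymptotic expansion of $\theta$.

If the two expansions differed, the first nonzero term of their difference would give $u\ne\theta$ and $v(u-\theta)\in\mathbb Q\,v(s)$. So they agree. The coefficients therefore satisfy $f_k=g_{dk+j}$ for all $k$, and Lemma 3.2 gives $\hat f\in\hat{\mathcal O}_1$.

**The case $m\ge2$.** We restrict $f$ to a generic line. Let $w=(w_2,\dots,w_m)$. Consider the definable sets $E\subset T\times\mathbb R^{m-1}$ whose fibre $E_t$ is dense for a.e. $t$. They form a proper filter, because a dense definable set has dense interior. Let $\mathfrak q$ be an ultrafilter containing this filter. Then:

- $D\times\mathbb R^{m-1}\in\mathfrak q$ for every $D\in\mathfrak p$.
- If $E\in\mathfrak q$, then $E_t$ has nonempty interior for $\mathfrak p$-a.e. $t$. Otherwise the complement of $E$ would belong to $\mathfrak q$.

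The family $s\mapsto f(t,(s,sw))$, with parameters $(t,w)$, is $C^k$ over $T_k\times\mathbb R^{m-1}$. Its $k$-th Taylor coefficient is the polynomial in $w$
$$P_k(t,w)=\sum_{|\alpha|=k}f_\alpha(t)\,w_2^{\alpha_2}\cdots w_m^{\alpha_m}.$$

Apply the case $m=1$ to this family and $\mathfrak q$. We obtain a series $G=\sum_{k\ge1}G_k(X)S^k$, converging near a closed polydisc of radius $\varepsilon$, and definable maps $b,c$ on $T\times\mathbb R^{m-1}$. The tuple $c$ is infinitesimal along $\mathfrak q$. For each $k\ge1$, the identity
$$P_k(t,w)=G_k(c(t,w))\,b(t,w)^k\tag{3}$$
holds on some set $E^{(k)}\in\mathfrak q$.

Apply Lemma 3.3 to $b$ and $c$, compatibly with the set $\{\max_i|c_i|<\varepsilon\}$. Let $E$ be the cell that belongs to $\mathfrak q$. Its fibres are open and connected, they are nonempty for a.e. $t$, and $\max_i|c_i|<\varepsilon$ on $E$.

Fix $k$. For a.e. $t$, both sides of (3) are analytic on $E_t$. They agree on $(E\cap E^{(k)})_t$, which has nonempty interior. Hence, for a.e. $t$, the identity (3) holds on all of $E_t$. Note that $E$ does not depend on $k$.

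Choose $w_0\in K^{m-1}$ with $w_0(t)\in E_t$ a.e. By Lemmas 3.3 and 3.1, the family
$$\psi(s,w)=f(t,0)+G\big(c(t,w_0+w),\ b(t,w_0+w)\,s\big)$$
lies in $\mathcal O_m$, formed with respect to $\mathfrak p$. By (3),
$$\hat\psi(s,w)=\sum_{k\geq 0}P_k(t,w_0+w)\,s^k=\hat f\big(s,\,s(w_0+w)\big).$$

Put $J(y_1,y')=\hat f(y_1,\,y'+w_0y_1)$. Then $J(s,sw)=\hat\psi(s,w)$. So the coefficient of $y^\alpha$ in $J$ is the coefficient of $\hat\psi$ with index $(|\alpha|,\alpha_2,\dots,\alpha_m)$. Lemma 3.2 gives $J\in\hat{\mathcal O}_m$. Undoing the linear substitution by Lemma 3.1(b), we get $\hat f\in\hat{\mathcal O}_m$. ∎

## 6. Proof of Theorem 1

**Step 1.** We show that every ultrafilter $\mathfrak p$ contains an analytic cell $D_{\mathfrak p}$ of one of the four types. Here $N$ may depend on $\mathfrak p$, and properties 1 and 2 are not yet required.

If $T_k\notin\mathfrak p$ for some $k$, choose a cell in $\mathfrak p$ contained in $T\setminus T_k$. It has type (R).

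Otherwise, Theorem 5.1 gives $g\in\mathcal O_m$ with $\hat g=\hat f$. Put $h=f-g$ and $\rho(t)=\operatorname{ord}h_t$. By (O), for each $k$ we have $\rho\ge k$ a.e. There are three cases.

- If $h_t=0$ a.e., we get a cell of type (A).
- If $h_t\ne0$ and $\rho=\infty$ a.e., we get a cell of type (F).
- Otherwise $\rho$ is real-valued a.e. Choose an analytic cell in $\mathfrak p$ on which $g$ is convergent and $\rho$ is analytic. This cell meets every set $\{\rho\ge k\}$, so it has type (P).

**Step 2.** We argue by induction on $d=\dim T$, the empty set being trivial. By compactness, finitely many $D_{\mathfrak p}$ cover $T$. Partition $T$ into analytic cells $Z$, each contained in one of them.

Cells of dimension less than $d$ are handled by induction. Types (A) and (R) pass to subcells. It remains to treat a cell $Z\subset D_{\mathfrak p}$ of dimension $d$, where $D_{\mathfrak p}$ has type (F) or (P). Such a $Z$ is open in $D_{\mathfrak p}$.

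Suppose that $\dim(Z\cap T_k)<d$ for some $k$. Then we apply induction to $Z\cap T_k$ and partition $Z\setminus T_k$ into cells of type (R).

Otherwise every $Z\cap T_k$ has nonempty interior in $Z$, and we keep $Z$. In case (F), no $h_t$ is analytic, so $Z\cap T_\omega=\emptyset$. Properties 1 and 2 follow.

In case (P), $\rho$ is a nonconstant analytic function on the connected manifold $D_{\mathfrak p}$. Hence $\rho^{-1}(\mathbb N)$ is closed and nowhere dense in $D_{\mathfrak p}$. By (O),
$$Z\cap T_\omega\subset\rho^{-1}(\mathbb N),\tag{4}$$
which gives property 1. For each $k$ there is $t\in Z\cap T_k$ with $\rho(t)\notin\mathbb N$. Then $t\notin T_\omega$, and $\rho(t)\ge k$ by (O). This gives property 2, and shows that $\rho$ is unbounded above on $Z$.

Let $N$ be the largest of the finitely many integers attached to cells of type (R), or $0$ if there are none. If only types (A) and (R) occur, then $T_N=T_\omega$. If another type occurs, property 2 shows that $T_k\neq T_\omega$ for every $k$. ∎

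We record a special case.

**Corollary 6.1.** *If every germ $f_t$ is analytic, then $T$ has a finite definable partition over each piece of which $f$ is a convergent family.*

## 7. Proof of Theorem 2

**Lemma 7.1.** *Let $f$ be a family. Suppose that for each $t$ there is an open ball centred at $0$ such that $f(t,\cdot)$ is analytic on each of its diameters. Then $f$ has the Tamm property.*

*Proof.* Suppose that Theorem 1 produces a cell $Z$ of type (F) or (P), with $f=g+h$. The germs $s\mapsto h(t,sw)$, for $t\in Z$ and $|w|=1$, are analytic. Their order is a definable function of $(t,w)$ with values in $\mathbb N\cup\{\infty\}$. By o-minimality, its finite values are all less than some $k$.

By property 2, there is $t\in Z$ with $h_t\ne0$ and $\operatorname{ord}h_t\ge k$. For this $t$, every germ $s\mapsto h(t,sw)$ is zero. Since $h(t,\cdot)$ is analytic on each diameter of a small ball, it vanishes on that ball. This contradicts $h_t\ne0$. ∎

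*Proof of Theorem 2.* Put $T=U\times\mathbb R^m$, with points $\tau=(t,x,w)$, and consider the one-variable family
$$\tilde f(\tau,s)=f(t,x+sw).$$

Let $g$ be a convergent one-variable family over a definable set $D\subset T$, and put $h=\tilde f-g$. Let $D^{(k)}$ be the set of $\tau\in D$ such that each of the two germs $h(\tau,\pm s)$ at $s=0^+$ is either zero or has absolute value between $s^k$ and $s^{-k}$. These sets are definable and increase with $k$.

**Claim.** $D=D^{(k)}$ for some $k$.

Let $\mathfrak p$ be an ultrafilter containing $D$, and take $\mathcal R=\mathbb R_{\mathrm{an}}$. Let $\Delta$ be the convex hull of $\mathbb Q\,v(s)$ in $\Gamma$. For $u\in H^\times$, we have $v(u)\in\Delta$ if and only if $s^k\le|u|\le s^{-k}$ for some $k$. In particular $\Delta\supset\Gamma(L_0)$. Take $M$ as in Lemma 4.2(c).

For every $u\in\mathcal T(U)$, the classes of $u(t,x\pm sw)$ lie in $M$. This follows by induction on the construction of $u$:

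- Coordinates and definable functions of $t$ give elements of $K[s]$.
- $M$ is closed under subanalytic functions and $\log$.
- In a definition by cases, $\mathfrak p^+$ selects one case for each sign.
- A tempered exponential has value in $\Delta$.

We also have $g(\tau,\pm s)\in K\langle s\rangle\subset M$. So $h(\tau,\pm s)\in M$. Since $\Gamma(M)\subset\Delta$, some $D^{(k)}$ belongs to $\mathfrak p$. Compactness proves the Claim.

Taking $D=T$ and $g=0$ shows that $f$ is tempered.

Now suppose that Theorem 1, applied to $\tilde f$, produces a cell $Z$ of type (F) or (P), with $\tilde f=g+h$. Take $k$ from the Claim for $D=Z$. Property 2 gives $\tau\in Z$ such that $h_\tau$ is continuous, nonzero, and of order greater than $k$. By the Claim, $h_\tau$ vanishes on both sides of $0$. By continuity it vanishes at $0$ too, a contradiction.

So $\tilde f$ has the Tamm property, say with integer $N_1$. Consequently, if $f(t,\cdot)$ is $C^{N_1}$ on an open ball, then it is analytic on every line segment in that ball. Lemma 7.1 therefore applies to the family $f(t,x+y)$ over the definable set
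$$\{(t,x)\in U: f(t,\cdot)\text{ is }C^{N_1}\text{ near }x\}.$$
It yields an integer $N_2$, and $N=\max(N_1,N_2)$ has the required property. ∎

**Remark 7.2.** Take $\mathfrak p$ principal, and let $\Delta$ consist of the values of the monomials $\ell_0^{r_0}\cdots\ell_k^{r_k}$ with real exponents. The same induction shows that, along a ray, every function in the classes of [KO, O1, O2] is zero or asymptotic to a constant times such a monomial. The function $\exp(-\sqrt{|\log|x||})$ belongs to $\mathcal T(\mathbb R)$ and does not have this form at $0$. So the class in Theorem 2 is strictly larger.

## 8. Proof of Theorem 3

Write $\mathcal S=(\mathcal R,\exp)$ with $\mathcal R$ as in Section 2. The following lemma is trivial when $\mathcal S=\mathbb R_{\mathrm{an},\exp}$.

**Lemma 8.1.** *Let $f$ be an $\mathcal S$-definable family over $T$, and let $D\subset T_\omega$ be definable in $\mathbb R_{\mathrm{an},\exp}$. There is an $\mathcal S$-definable set $D'$ with $D\subset D'\subset T_\omega$.*

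*Proof.* First let $m=1$, and let $\mathfrak p$ be an ultrafilter containing $D$. By Corollary 6.1, the classes $u_\pm$ of $f(t,\pm s)$ lie in the field $K\langle s\rangle$ formed with $\mathbb R_{\mathrm{an}}$. That field has value group $\mathbb Q\,v(s)$ and contains the field $K\langle s\rangle$ formed with $\mathcal R$. So the second alternative of Proposition 4.3 for $\mathcal R$ is impossible, and $u_\pm$ lie in the smaller field.

Combine the expressions for $u_+$ and $u_-$, and use one more parameter for the value at $s=0$. We obtain an $\mathcal R$-definable family $\Phi$ over some $\mathbb R^l$ such that
$$Y=\{t\in T:\ f_t=\Phi_\eta\text{ for some }\eta\in\mathbb R^l\}\in\mathfrak p.$$
The set $Y$ is $\mathcal S$-definable. By Theorem 2, the subanalytic family $\Phi$ has the Tamm property, say with integer $N$. Thus $Y\cap T_N$ is an $\mathcal S$-definable subset of $T_\omega$ that belongs to $\mathfrak p$. By compactness, finitely many such sets cover $D$. Let $D'$ be their union.

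Now let $m$ be arbitrary. By Corollary 6.1 and definable choice, there is a definable $r:D\to(0,\infty)$ such that $f(t,\cdot)$ is analytic on $\{|y|<r(t)\}$. Apply the case $m=1$ to the family $s\mapsto f(t,y+sw)$ and the set
$$\{(t,y,w): t\in D,\ |y|<r(t)\}.$$
This gives an $\mathcal S$-definable superset $E$ over which that family is analytic.

Let $T'$ be the set of $t\in T$ for which there is a ball $B$ centred at $0$ with $\{t\}\times B\times\mathbb R^m\subset E$. Then $T'$ is $\mathcal S$-definable and contains $D$. Lemma 7.1 applies over $T'$, so $T'\cap T_\omega=T'\cap T_N$ for some $N$. Take this set as $D'$. ∎

*Proof of (c).* Let $D$ be the union of the cells of type (A) in Theorem 1, and take $D'$ from Lemma 8.1. The interior of $T_\omega$ in $T$ meets no cell of type (R). By property 1, it meets no cell of type (F) or (P) either. So it is contained in $D$. Since $D\subset D'\subset T_\omega$, it equals the interior of $D'$ in $T$, which is $\mathcal S$-definable.

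If $T_\omega$ is definable, then it is $\mathcal S$-definable by Lemma 8.1. Otherwise, choose a definable $D\subset T$ of least dimension such that $D\cap T_\omega$ is not definable. Theorem 1 over $D$ yields a cell $Z$ such that $Z\cap T_\omega$ is not definable, and this cell must have type (P).

Each level set of $\rho$ in $Z$ has dimension less than $\dim D$, so it meets $T_\omega$ in a definable set. Hence $\rho(Z\cap T_\omega)$ is infinite. By (4), it is contained in $\mathbb N$. Extending $\rho$ by $0$ outside $Z$ gives the required function.

*Proof of (a).* Apply (c) to the family $f(x+y)$ with parameter $x$. Here $T_\omega$ is open.

*Proof of (b).* Let $X$ be the given set. For a coordinate projection $\pi$, let $X_\pi$ consist of the points $x\in X$ near which $X$ is the graph of a continuous map over a neighbourhood of $\pi(x)$. The set $X_\pi$ is $\mathcal S$-definable.

The germs at $\pi(x)$ of the components of these maps form $\mathcal S$-definable families over $X_\pi$. For each component, the set of $x$ where the germ is analytic is open in $X_\pi$, so it is $\mathcal S$-definable by (c). Finally, $X$ is an analytic submanifold near $x$ if and only if, for some $\pi$, we have $x\in X_\pi$ and all the components are analytic. ∎

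## 9. Proof of Theorem 4

Apply Corollary 6.1 to the family $f(t,x+y)$ over $U$. On each of finitely many definable pieces of $U$, it has the form (1), with $a,b,c$ depending on $(t,x)$.

Choose a definable $r(t,x)>0$ such that $|b(t,x)|\,r(t,x)<\varepsilon$ and the real ball of radius $r(t,x)$ about $x$ lies in $U_t$. Let $B_{t,x}\subset\mathbb C^m$ be the open Euclidean ball with the same centre and radius. The function
$$F_{t,x}(z)=a(t,x)+G\big(c(t,x),\ b(t,x)(z-x)\big)$$
is holomorphic on $B_{t,x}$. By the identity theorem, it equals $f(t,\cdot)$ on $B_{t,x}\cap\mathbb R^m$.

A nonempty intersection $B_{t,x}\cap B_{t,x'}$ is open, convex and invariant under conjugation. It therefore meets $\mathbb R^m$ in a nonempty open set. The functions $F_{t,x}$ and $F_{t,x'}$ agree on that set, and hence on the whole intersection. So they glue to a holomorphic function $F(t,\cdot)$ on
$$V_t=\bigcup_{x\in U_t}B_{t,x}.$$

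Only finitely many series $G$ occur, and their real and imaginary parts on the closed polydiscs are subanalytic. Hence $V$ and $F$ are definable. ∎
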